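\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\gap}{\mathtt{gap}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Mixing of the critical Dyson model]{Mixing time of the critical Dyson model\\ is polynomial in the volume}
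\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Glauber dynamics for the ferromagnetic Ising model is expected to slow down polynomially at the critical temperature. The existing proofs rely either on planarity or on mean-field critical behavior. For Dyson's one-dimensional model, with couplings $|x-y|^{-1-\alpha}$, neither is available when $\frac12\le\alpha<1$.

We prove that the critical Dyson model mixes in polynomial time for every $0<\alpha<1$, under any boundary condition. The result holds on $\Z^d$ for all translation-invariant couplings comparable to $|x-y|^{-d-\alpha}$ with $\alpha<1$, and does not use reflection positivity. We also show that the inverse-gap diverges as a power of $\beta_c-\beta$ in the high-temperature phase, and that on a free box of side $L$ it is $\exp[\Theta(L^{d-\alpha})]$ at every $\beta>\beta_c$. For the hierarchical Ising model, the polynomial bound at criticality holds in the full range $0<\alpha<d$.
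\end{abstract}
\maketitle

\section{Introduction}

The \emph{long-range Ising model} on $\Z^d$ is specified by an exponent $\alpha>0$ and an even function $J$ with $J(0)=0$ and
\begin{equation}\label{eq-J}
a\,|x|^{-d-\alpha}\le J(x)\le |x|^{-d-\alpha}\qquad(x\ne0),
\end{equation}
where $|\cdot|$ is the sup-norm and $0<a\le1$ is fixed. The case $d=1$, $J(x)=|x|^{-1-\alpha}$ is the \emph{Dyson model}. On the box $\Lambda_L=\{1,\ldots,L\}^d$, the Gibbs measure at inverse-temperature $\beta$ gives $\sigma\in\{\pm1\}^{\Lambda_L}$ a probability proportional to
\[
\exp\Big(\frac\beta2\sum_{x,y\in\Lambda_L}J(x-y)\sigma_x\sigma_y+\beta\sum_{x\in\Lambda_L,\ y\notin\Lambda_L}J(x-y)\sigma_x\tau_y\Big).
\]
Here $\tau$ is the \emph{boundary condition}. It takes values in $\{-1,0,1\}$, and $\tau\equiv0$ is called \emph{free}. We write $\beta_c$ for the threshold above which the spontaneous magnetization is positive. Dyson \cite{Dyson} showed that $\beta_c$ is finite, even in one dimension, when $\alpha<1$.

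In the continuous-time heat-bath \emph{Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. We denote the spectral gap of this chain by $\gap$. Its mixing time $\tmix$ is the first time at which the total-variation distance from equilibrium is at most $1/\mathrm e$ for every starting state.

The theory of dynamic critical phenomena \cite{HH} predicts three regimes. The inverse-gap should be bounded for $\beta<\beta_c$, polynomial in $L$ at $\beta_c$, and exponential in the energy of an interface for $\beta>\beta_c$. The critical regime is the hard one. Polynomial bounds are known for the nearest-neighbor model on $\Z^2$, and for a number of models with mean-field exponents (see Subsection~\ref{sub-background}).

The Dyson model is the simplest translation-invariant example outside these two classes. Its exponents are of mean-field type for $\alpha<\frac12$, acquire logarithmic corrections at $\alpha=\frac12$, and are predicted to vary non-trivially with $\alpha$ for $\frac12<\alpha<1$ \cite{FMN}. We prove the polynomial bound throughout this range.

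\begin{maintheorem}\label{thm-1}
Fix $d\ge1$ and $0<\alpha<1$, and let $J$ satisfy \eqref{eq-J}. There is a constant $c=c(d,\alpha,a)$ such that at $\beta=\beta_c$, under any boundary condition, the Glauber dynamics on $\Lambda_L$ satisfies
\[
\gap^{-1}=O(L^c)\qquad\text{and}\qquad\tmix=O(L^c).
\]
Under the free boundary condition, both quantities have order at least $L^\alpha$.
\end{maintheorem}

As far as we know, this is the first polynomial upper bound for a critical Ising model on $\Z^d$ that is neither planar nor mean-field. In one dimension, the condition $\alpha<1$ covers every case in which the question arises. For $\alpha>1$ there is no phase transition. For $\alpha=1$ an interface costs only $O(\log L)$, so the canonical paths of \cite{BKMP} give a polynomial bound at all temperatures.

Our second result treats the two sides of the critical point. Let $\chi_\beta$ denote the susceptibility of the infinite system.

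\begin{maintheorem}\label{thm-2}
Under the assumptions of Theorem~\ref{thm-1}, the following holds.
\begin{enumerate}[(i)]
\item For $\beta<\beta_c$, let $\Gamma(\beta)$ be the supremum of $\gap^{-1}$ over all $L$ and all boundary conditions. Then $\chi_\beta\le\Gamma(\beta)\le(2\chi_\beta)^c$ for some $c=c(d,\alpha,a)$, and
\[
\Gamma(\beta)=(\beta_c-\beta)^{-\Theta(1)}\qquad\text{as }\beta\uparrow\beta_c .
\]
\item For every fixed $\beta>\beta_c$, under the free boundary condition, both $\gap^{-1}$ and $\tmix$ are $\exp[\Theta(L^{d-\alpha})]$. The upper bounds hold under any boundary condition.
\end{enumerate}
\end{maintheorem}

The two theorems together confirm all three predicted regimes, with no range of temperatures left out.

\subsection{Background}\label{sub-background}
Polynomial mixing at criticality was first proved on the complete graph \cite{LLP,DLP1}. Ding, Lubetzky and Peres \cite{DLP} then proved it for the regular tree, where the role of $L$ is played by the height. They showed that reducing the height by a constant factor changes the gap by at most a constant factor, uniformly over boundary conditions. Lubetzky and Sly \cite{LS} used a recursion of the same type on $\Z^2$, with planar crossing estimates as the static input. Polynomial bounds are now also known on bounded-degree graphs at the tree uniqueness threshold \cite{BBD,PS,CCYZ,CJMYZ}.

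The closest earlier result is due to Bauerschmidt and Dagallier \cite{BD}. For a general ferromagnet, they bound the inverse log-Sobolev constant by a quantity of the form $\exp(C\int_0^\beta\chi_s\,ds)$. This is polynomial when the mean-field bound $\chi_\beta\le C/(\beta_c-\beta)$ holds. It therefore covers $\Z^d$ for $d\ge5$. By \cite{AF}, it also covers reflection-positive long-range models with $\alpha<\min(2,d/2)$, so in that case polynomial upper bounds were already known.

If instead $\chi_\beta$ diverges like $(\beta_c-\beta)^{-\gamma}$ with $\gamma>1$, the estimate of \cite{BD} is only stretched-exponential. Such a divergence is expected for the Dyson model with $\alpha>\frac12$. Slade \cite{Slade} proved it for a weakly coupled $\varphi^4$ version of the model, for $\alpha$ slightly above $\frac12$.

\subsection{The hierarchical model}\label{sub-hier}
Fix $0<\alpha<d$ and let $L=2^n$. For each $i\le n$, partition $\Lambda_L$ into cubes of side $2^i$. In the \emph{hierarchical model} of \cite{Dyson}, the coupling $\beta J(x-y)$ between two distinct sites is replaced by
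\begin{equation}\label{eq-hier}
H_n(x,y)=\beta\sum_{i=1}^n2^{-i(d+\alpha)}\,\one\{x,y\text{ lie in the same cube of side }2^i\}.
\end{equation}
Its critical point $\beta_c$ is the supremum of those $\beta$ for which the second moment of the average spin has lower limit zero as $n\to\infty$.

The choice $d=3$, $\alpha=2$ is the standard hierarchical substitute for the three-dimensional nearest-neighbor model. Non-Gaussian renormalization fixed points for such models were constructed in \cite{BS,KW}. The spectral gap was studied by Bauerschmidt and Bodineau \cite{BB} in cases with a Gaussian fixed point, including the weakly coupled four-dimensional $\varphi^4$ model. Our method applies regardless of the nature of the fixed point.

\begin{maintheorem}\label{thm-3}
Fix $d\ge1$ and $0<\alpha<d$. For the hierarchical Ising model on $\Lambda_L$ at $\beta_c$, both $\gap^{-1}$ and $\tmix$ have order at least $L^\alpha$ and at most $L^c$, where $c=c(d,\alpha)$.
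\end{maintheorem}

\subsection{Techniques and proof ideas}
The plan of the proof comes from \cite{DLP}. One passes through logarithmically many scales, allows arbitrary boundary fields at each of them, and loses only a constant factor per scale. The loss is governed by the product of two competing quantities, which balance exactly at criticality. On the tree, these are a sum over order $h$ levels and a reconstruction estimate of order $1/h$.

In our setting the scale is the \emph{range of the interaction}. We subtract a constant from $J$ and keep the positive part, which gives a ferromagnet of range $\ell$, and we halve $\ell$ at each step. One step removes couplings of total strength $O(\ell^{-\alpha})$ per site and creates an uncontrolled external field. Its cost is exponential in the product of that strength with the worst-case susceptibility (Lemma~\ref{lem-step}). This lemma is the argument of \cite{BD}, applied to an arbitrary pair of couplings and written in the entropic form of Chen and Eldan \cite{CE}. The worst field is the zero field, by an inequality of Ding, Song and Sun \cite{DSS}. The version of that inequality for trees \cite{BKMP} serves the same purpose in \cite{DLP}.

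The matching static estimate is that the truncated critical model has susceptibility $O(\ell^\alpha)$ (Proposition~\ref{prop-chi}). This is where we gain over \cite{BD}. Lowering $\beta$ by $\ell^{-\alpha}$ removes the same total strength, but it is expected to leave a susceptibility of order $\ell^{\alpha\gamma}$. Removing the long bonds first is more efficient.

The static estimate is proved in two steps. First, if the magnetization of an $\ell$-cube were too large in the truncated model, then the removed bonds would align neighboring cubes at every larger scale and create long-range order. This bounds the correlations up to distance $\ell$. Second, the Simon--Lieb inequality extends the bound to all distances, and here we need $\alpha<1$.

The first step uses Dyson's hierarchical comparison. It is an Ising counterpart of Hutchcroft's argument for long-range percolation \cite{Hut1}. Cut-off models also play a central role in his later work \cite{Hut2}, and averaged Simon--Lieb estimates for $\alpha<1$ appear in the percolation setting in \cite{BaBe}.

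\subsection{Organization}
Section~\ref{sec-prelim} collects the standard tools. Section~\ref{sec-static} proves the susceptibility estimate. Sections~\ref{sec-upper} and~\ref{sec-lower} prove the upper and lower bounds in Theorem~\ref{thm-1}. Theorem~\ref{thm-2} is proved in Section~\ref{sec-off} and Theorem~\ref{thm-3} in Section~\ref{sec-hier}. Section~\ref{sec-open} lists some open problems.

\section{Preliminaries}\label{sec-prelim}
Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $d,\alpha,a$ and may change from line to line.

\subsection{Correlation inequalities}
A \emph{coupling} on a finite set $V$ is a symmetric matrix $K$ with non-negative entries and zero diagonal. Inequalities between couplings are entrywise. For $h\in\R^V$, let
\[
\mu_{K,h}(\sigma)\propto\exp\Big(\tfrac12\sum_{x,y\in V}K_{xy}\sigma_x\sigma_y+\sum_{x\in V}h_x\sigma_x\Big).
\]
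A boundary condition is a special case of an external field $h$. We write $\av{\cdot}_{K,V}$ for expectation when $h=0$, and set
\[
M_B=\sum_{x\in B}\sigma_x,\qquad \chi_V(K)=\max_{x\in V}\sum_{y\in V}\av{\sigma_x\sigma_y}_{K,V}.
\]

By the Griffiths inequalities, $\av{\sigma_x\sigma_y}_{K,V}$ is non-negative and increasing in both $K$ and $V$. By the FKG inequality, increasing functions are positively correlated under $\mu_{K,h}$. See \cite{FV} for both facts.

The Lebowitz inequality \cite{Leb} states that, at zero field, a four-point function is at most the sum of its three pairings. It has two consequences that we need. The first is
\begin{equation}\label{eq-fourth}
\av{M_B^4}\le3\av{M_B^2}^2.
\end{equation}
The second is that for couplings $K$ and $D$,
\begin{equation}\label{eq-derivative}
\frac{d}{dt}\av{\sigma_x\sigma_y}_{K+tD}\le\sum_{u,v}\av{\sigma_x\sigma_u}_{K+tD}\,D_{uv}\,\av{\sigma_v\sigma_y}_{K+tD}.
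\end{equation}

\begin{theorem}[\cite{DSS}]\label{thm-DSS}
For any coupling $K$ on $V$, any $h\in\R^V$ and any $x,y\in V$,
\[
\Cov_{\mu_{K,h}}(\sigma_x,\sigma_y)\le\av{\sigma_x\sigma_y}_{K,V}.
\]
\end{theorem}

These covariances are non-negative by FKG. Hence the covariance matrix of $\mu_{K,h}$ has operator norm at most $\chi_V(K)$, for every $h$.

\subsection{The critical point}
For a summable translation-invariant coupling $K_{xy}=K(x-y)$ on $\Z^d$, define
\[
G_K(x)=\sup_V\av{\sigma_0\sigma_x}_{K,V},\qquad\chi(K)=\sum_xG_K(x),
\]
where the supremum is over finite sets containing $0$ and $x$. Thus $\chi_\beta=\chi(\beta J)$. By \cite{ABF}, $\chi_\beta$ is finite for $\beta<\beta_c$ and infinite for $\beta>\beta_c$.

The Simon--Lieb inequality (\cite{Simon,Lieb}; see \cite{DT} for this form) states that for $w\in S\subset V$ and $z\in V\setminus S$,
\[
\av{\sigma_w\sigma_z}_{K,V}\le\sum_{x\in S}\sum_{y\in V\setminus S}\av{\sigma_w\sigma_x}_{K,S}\,K_{xy}\,\av{\sigma_y\sigma_z}_{K,V}.
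\]

\begin{claim}\label{clm-SL}
Let $K$ be translation-invariant and let $S\ni0$ be finite. If
\[
\varphi_K(S):=\sum_{x\in S,\ y\notin S}\av{\sigma_0\sigma_x}_{K,S}\,K(y-x)<1,
\]
then $\chi(K)\le(1-\varphi_K(S))^{-1}\sum_{x\in S}G_K(x)$.
\end{claim}
\begin{proof}
Let $V$ be finite and let $w$ attain the maximum in $\chi_V(K)$. Apply the Simon--Lieb inequality with the set $(w+S)\cap V$ and sum over $z$. By monotonicity,
\[
\chi_V(K)\le\sum_{x\in S}G_K(x)+\varphi_K(S)\chi_V(K).
\]
Rearrange and let $V\uparrow\Z^d$.
\end{proof}

We will also use the following surface estimate. For $\alpha<1$ and a cube $Q$ of side $L$,
\begin{equation}\label{eq-surface}
\sum_{x\in Q,\ y\notin Q}J(x-y)\le C\sum_{r=1}^LL^{d-1}r^{-\alpha}\le CL^{d-\alpha}.
\end{equation}

\subsection{Tensorization of entropy}
For a measure $\nu$ on $\{\pm1\}^V$ and $f>0$, let $\Ent_\nu f=\nu(f\log f)-\nu(f)\log\nu(f)$. Write $\Ent_x$ and $\Var_x$ for entropy and variance under $\nu$ conditioned on all spins except $\sigma_x$. Define $\T_V(K)$ to be the least constant $T$ such that
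\[
\Ent_\nu f\le T\sum_{x\in V}\nu(\Ent_xf)\qquad\text{for all $f>0$ and all }\nu=\mu_{K,h},\ h\in\R^V.
\]
Entropy is subadditive on product spaces, so $\T_V(0)=1$. For the same reason, if $V$ splits into parts with no coupling between them, then $\T_V(K)$ is at most the largest of the constants of the parts.

We have the variational formula
\begin{equation}\label{eq-variational}
\nu(\Ent_xf)=\inf_g\,\nu\big(f\log(f/g)-f+g\big),
\end{equation}
where $g$ ranges over positive functions that do not depend on $\sigma_x$. The same formula with $g$ constant gives $\Ent_\nu f$. In particular, $\nu(\Ent_xf)$ is concave in $\nu$. Since the integrand is non-negative, we also obtain the usual perturbation bound: if $K'\le K$ and $w=\frac12\sum_{x,y}(K-K')_{xy}$, then
\begin{equation}\label{eq-perturb}
\T_V(K)\le\mathrm e^{4w}\,\T_V(K').
\end{equation}

The Dirichlet form of the dynamics for $\nu$ is $\mathcal E(f)=\sum_x\nu(\Var_xf)$, and $\gap=\inf_f\mathcal E(f)/\Var_\nu f$.

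\begin{claim}\label{clm-mix}
The Glauber dynamics for $\nu=\mu_{K,h}$ satisfies
\[
\gap^{-1}\le\T_V(K),\qquad(1-\log2)\,\gap^{-1}\le\tmix\le\T_V(K)\Big(\log\log\frac1{\min_\sigma\nu(\sigma)}+2\Big).
\]
\end{claim}
\begin{proof}
For the first bound, apply the definition of $\T_V(K)$ to $1+\epsilon f$ and let $\epsilon\to0$. The second holds because the worst-case distance from equilibrium at time $t$ is at least $\frac12\mathrm e^{-t\,\gap}$. For the third, Jensen's inequality bounds $\Ent_xf$ by the conditional covariance of $f$ and $\log f$. So relative entropy decays at rate at least $1/\T_V(K)$, and Pinsker's inequality gives the claim.
\end{proof}

For the models in Theorems~\ref{thm-1}--\ref{thm-3}, $\log(1/\min\nu)=O(L^d)$ at each fixed $\beta$. Therefore $\tmix=O(\T_{\Lambda_L}\log L)$.

\section{Susceptibility of the truncated model}\label{sec-static}
For $k\ge0$, define the truncated coupling
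\[
J_k(x)=\beta\big(J(x)-2^{-k(d+\alpha)}\big)_+ ,
\]
and abbreviate $G_k=G_{J_k}$. The sequence $J_k$ increases from $J_0=0$ to $\beta J$, and $J_k(x)=0$ when $|x|\ge2^k$. By \eqref{eq-J}, for $x\ne0$,
\begin{equation}\label{eq-remainder}
a\beta\,(2^k\vee|x|)^{-d-\alpha}\le\beta J(x)-J_k(x)\le\beta\,2^{-k(d+\alpha)}.
\end{equation}
The goal of this section is the following estimate.

\begin{proposition}\label{prop-chi}
Let $0<\alpha<1$. There is a constant $A=A(d,\alpha,a)$ such that for all $\beta\le\beta_c$ and $k\ge0$,
\[
\beta\,\chi(J_k)\le A\,2^{k\alpha}.
\]
In particular, taking $k=0$ gives $\beta_c\le A$.
\end{proposition}

\subsection{From one scale to all larger scales}
Let $K$ be a coupling on a finite set $W\subset\Z^d$, and let $Q\subset W$ be a cube of side $2^n\ell$. For $0\le i\le n$, partition $Q$ into cubes of side $2^i\ell$, which we call the cubes of \emph{generation} $i$. Given $\epsilon>0$, put $g_i=\epsilon(2^i\ell)^{-d-\alpha}$. Set $K^{(0)}=K$, and obtain $K^{(i)}$ from $K^{(i-1)}$ by adding $g_i$ to every pair of distinct sites in a common cube of generation $i$.

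Two sites $x,y$ share such a cube only if $2^i\ell>|x-y|$. Summing a geometric series gives
\begin{equation}\label{eq-added}
K^{(n)}_{xy}-K_{xy}\le2\epsilon\,(\ell\vee|x-y|)^{-d-\alpha}.
\end{equation}

\begin{lemma}\label{lem-amplify}
Let $0<\alpha<d$. There is a constant $U=U(d,\alpha)$ with the following property. Suppose that $\av{M_B^2}_{K,W}\ge S$ for every cube $B$ of generation $0$, and that $\epsilon S\ge U\ell^{d+\alpha}$. Then
\[
\av{M_Q^2}_{K^{(n)},W}\ge\tfrac12\,4^{dn}S.
\]
\end{lemma}
\begin{proof}
Let $S_i$ be the minimum of $\av{M_B^2}_{K^{(i)},W}$ over the cubes $B$ of generation $i$, and let $u_i=g_{i+1}S_i$. We first show that for $i<n$,
\begin{equation}\label{eq-S-recursion}
S_{i+1}\ge4^dS_i\big(1-3u_i^{-1/2}\big)\qquad\text{whenever }u_i>1.
\end{equation}

Fix a cube $B$ of generation $i+1$. It consists of $N=2^d$ cubes $B_1,\ldots,B_N$ of generation $i$. Write $g=g_{i+1}$, and let $\nu$ be the zero-field measure with coupling $K^{(i)}$. Adding $g$ to all pairs inside $B$ reweights $\nu$ by $\exp(gM_B^2/2)$. The function $t\mapsto\log\nu(\mathrm e^{tM_B^2/2})$ is convex and vanishes at $0$. Combining this with Griffiths' inequality, we get
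\begin{equation}\label{eq-convex}
\av{M_B^2}_{K^{(i+1)},W}\ge\frac{\nu\big(M_B^2\,\mathrm e^{gM_B^2/2}\big)}{\nu\big(\mathrm e^{gM_B^2/2}\big)}\ge\frac2g\log\nu\big(\mathrm e^{gM_B^2/2}\big).
\end{equation}

Let $0<\delta<1$ and $s=\sqrt{(1-\delta)S_i}$. By \eqref{eq-fourth} and the Paley--Zygmund inequality, $\nu(|M_{B_j}|\ge s)\ge\delta^2/3$ for each $j$. By spin-flip symmetry, $\nu(M_{B_j}\ge s)\ge\delta^2/6$. These events are increasing, so FKG gives
\[
\nu(M_B\ge Ns)\ge(\delta^2/6)^N.
\]
Substituting this in \eqref{eq-convex} yields
\[
S_{i+1}\ge N^2(1-\delta)S_i-\frac{2N}g\log\frac6{\delta^2}.
\]
Now take $\delta=u_i^{-1/2}$. Since $N\ge2$ and $\log(6u)\le2\sqrt u$ for $u\ge1$, we obtain \eqref{eq-S-recursion}.

In terms of $u_i$, inequality \eqref{eq-S-recursion} reads
\[
u_{i+1}\ge2^{d-\alpha}u_i\big(1-3u_i^{-1/2}\big).
\]
By assumption, $u_0\ge u_*:=2^{-d-\alpha}U$. Choose $U$ so large that
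\[
1-3u_*^{-1/2}\ge2^{-(d-\alpha)/2}\qquad\text{and}\qquad3u_*^{-1/2}\sum_{i\ge0}2^{-i(d-\alpha)/4}\le\tfrac12.
\]
The first condition gives $u_i\ge2^{i(d-\alpha)/2}u_*$ by induction. The second then gives $\prod_{i<n}(1-3u_i^{-1/2})\ge\frac12$. Iterating \eqref{eq-S-recursion} completes the proof.
\end{proof}

There is no long-range order below $\beta_c$, so the hypothesis of the lemma must fail there. This bounds the correlations of the truncated model up to the truncation scale.

\begin{lemma}\label{lem-local}
For $\beta<\beta_c$ and $k\ge1$,
\[
\beta\sum_{|x|\le2^{k-1}}G_k(x)\le A_1\,2^{k\alpha},\qquad\text{where }A_1=2^{d+1}U/a.
\]
\end{lemma}
\begin{proof}
Put $\ell=2^k$, $\epsilon=a\beta/2$ and $S=U\ell^{d+\alpha}/\epsilon$. Let $B$ be a cube of side $\ell$. We claim that
\begin{equation}\label{eq-block}
\sum_{x,y\in B}G_k(y-x)\le S.
\end{equation}

If not, then $\av{M_B^2}_{J_k,V}\ge S$ for some finite $V\supset B$. Let $Q$ be a cube of side $2^n\ell$, tiled by translates of $B$, and let $W$ be the union of the corresponding translates of $V$. By monotonicity, the hypothesis of Lemma~\ref{lem-amplify} holds with $K=J_k$. Moreover, $K^{(n)}\le\beta J$ by \eqref{eq-remainder} and \eqref{eq-added}. Therefore
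\[
\chi_\beta\,2^{dn}\ell^d\ge\av{M_Q^2}_{\beta J,W}\ge\tfrac12\,4^{dn}S\qquad\text{for every }n.
\]
This contradicts $\chi_\beta<\infty$, and proves \eqref{eq-block}.

Each $z$ with $|z|\le\ell/2$ equals $y-x$ for at least $(\ell/2)^d$ pairs $x,y\in B$. The lemma now follows from \eqref{eq-block}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-chi}}
The quantity $\chi(J_k)$ is a supremum of finite-volume sums, each continuous in $\beta$. We may therefore assume that $\beta<\beta_c$.

Let $m\ge1$ be an integer to be chosen below, and put $R=2^{k+m-1}$. Since $J_k\le J_{k+m}$, Lemma~\ref{lem-local} gives
\begin{equation}\label{eq-R}
\beta\sum_{|x|\le R}G_k(x)\le A_1\,2^{(k+m)\alpha}.
\end{equation}
We will apply Claim~\ref{clm-SL} to one of the cubes $D_r=\{x:|x|\le r\}$, where $0\le r<R$. A pair $(x,y)$ contributes to $\varphi_{J_k}(D_r)$ only when $|x|\le r<|y|$, and this happens for at most $|y-x|$ values of $r$. Hence
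\[
\sum_{r=0}^{R-1}\varphi_{J_k}(D_r)\le\sum_{|x|\le R}G_k(x)\sum_z|z|\,J_k(z).
\]
Because $\alpha<1$, the last sum is dominated by the longest bonds:
\[
\sum_z|z|\,J_k(z)\le\beta\sum_{0<|z|<2^k}|z|^{1-d-\alpha}\le C\beta\,2^{k(1-\alpha)}.
\]
It follows that for some $r<R$,
\[
\varphi_{J_k}(D_r)\le\frac{CA_1\,2^{(k+m)\alpha}\,2^{k(1-\alpha)}}{2^{k+m-1}}=2CA_1\,2^{-m(1-\alpha)}.
\]
Fix $m=m(d,\alpha,a)$ so that the right-hand side is at most $\frac12$. Claim~\ref{clm-SL} and \eqref{eq-R} then give $\beta\chi(J_k)\le2A_12^{m\alpha}\,2^{k\alpha}$. \qed

\section{The polynomial upper bound}\label{sec-upper}
By Claim~\ref{clm-mix}, the upper bounds in Theorem~\ref{thm-1} follow from the next result. It applies to arbitrary finite sets and arbitrary external fields.

\begin{theorem}\label{thm-tensor}
Let $0<\alpha<1$. There is a constant $c=c(d,\alpha,a)$ such that for every $\beta\le\beta_c$ and every finite nonempty $V\subset\Z^d$,
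\[
\T_V(\beta J)\le\big(2\min\{|V|,\chi_\beta\}\big)^c.
\]
\end{theorem}

\subsection{Removing one layer of couplings}
The step of the recursion is the following comparison. Its proof, which follows \cite{BD,CE}, is given in Subsection~\ref{sub-step}.

\begin{lemma}\label{lem-step}
Let $K'\le K$ be couplings on $V$, and let $\kappa=\max_x\sum_y(K-K')_{xy}$. Then
\[
\T_V(K)\le\exp\big(2\kappa\,\chi_V(K)\big)\,\T_V(K').
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm-tensor}}
Write $N=\min\{|V|,\chi_\beta\}$. We apply Lemma~\ref{lem-step} on $V$ with $K=J_{k+1}$ and $K'=J_k$. The difference $J_{k+1}-J_k$ vanishes at distances at least $2^{k+1}$, and by \eqref{eq-remainder} it is at most $\beta2^{-k(d+\alpha)}$. Its largest row sum in $V$ therefore satisfies
\[
\kappa_k\le\beta\,2^{-k(d+\alpha)}\min\{2^{(k+2)d},|V|\}.
\]
By Proposition~\ref{prop-chi}, and since $\beta\le A$,
\[
\beta\,\chi_V(J_{k+1})\le A\min\{2^{(k+1)\alpha},\chi_\beta\}.
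\]
Combining the two bounds gives
\[
\kappa_k\,\chi_V(J_{k+1})\le C\min\big\{1,\ |V|2^{-kd},\ \chi_\beta2^{-k\alpha}\big\}\le C\min\{1,N2^{-k\alpha}\}.
\]
Thus each scale costs at most a constant factor, and only $O(\log 2N)$ scales matter. Since $\T_V(J_0)=1$, for every $n$ we have
\[
\log\T_V(J_n)\le C\sum_{k\ge0}\min\{1,N2^{-k\alpha}\}\le C\log(2N).
\]
Finally, $J_n\to\beta J$ on the finite set $V$, so by \eqref{eq-perturb} the same bound holds for $\T_V(\beta J)$. \qed

\subsection{Proof of Lemma \ref{lem-step}}\label{sub-step}
Write $\chi=\chi_V(K)$, and fix $\nu=\mu_{K,h}$ and $f>0$. The symmetric matrix $P=K-K'+\kappa I$ has its eigenvalues in $[0,2\kappa]$.

We use Eldan's stochastic localization \cite{Eldan}. Sample $\sigma\sim\nu$, let $(B_t)$ be an independent standard Brownian motion in $\R^V$, and observe $Y_t=tP^{1/2}\sigma+B_t$ for $0\le t\le1$. The law of $\sigma$ given the observations up to time $t$ is
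\[
\nu_t(\sigma)\propto\nu(\sigma)\exp\Big(Y_t\cdot P^{1/2}\sigma-\frac t2\,\sigma\cdot P\sigma\Big).
\]
The diagonal of $P$ contributes only a constant factor, because $\sigma_x^2=1$. So $\nu_t$ is an Ising measure with coupling $(1-t)K+tK'$ and a random external field. Let $b_t=\nu_t(\sigma)\in\R^V$ be its mean. The process $(\nu_t)$ is a martingale, and for any function $\psi$ it satisfies the filtering equation
\begin{equation}\label{eq-filter}
d\nu_t(\psi)=\nu_t\big(\psi\,P^{1/2}(\sigma-b_t)\big)\cdot dW_t,
\end{equation}
where $W_t=Y_t-\int_0^tP^{1/2}b_s\,ds$ is a standard Brownian motion.

The coupling of $\nu_t$ lies between $0$ and $K$. By Theorem~\ref{thm-DSS} and Griffiths' inequality, every linear exponential tilt of $\nu_t$ has a covariance matrix of norm at most $\chi$. Taylor's formula then gives
\[
\log\nu_t\big(\mathrm e^{\lambda\cdot(\sigma-b_t)}\big)\le\tfrac12\chi\|\lambda\|_2^2\qquad(\lambda\in\R^V).
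\]
Put $F_t=\nu_t(f)$ and $v_t=\nu_t(f\sigma)/F_t-b_t$. By the variational characterization of entropy,
\[
\lambda\cdot v_t\le F_t^{-1}\Ent_{\nu_t}f+\tfrac12\chi\|\lambda\|_2^2 .
\]
Choosing $\lambda=v_t/\chi$, we obtain
\begin{equation}\label{eq-transport}
F_t\|v_t\|_2^2\le2\chi\Ent_{\nu_t}f.
\end{equation}

Now $\Ent_{\nu_t}f=\nu_t(f\log f)-F_t\log F_t$. The first term is a martingale, and $dF_t=F_t\,P^{1/2}v_t\cdot dW_t$ by \eqref{eq-filter}. It\^o's formula and \eqref{eq-transport} give
\[
\frac d{dt}\E\big[\Ent_{\nu_t}f\big]=-\frac12\,\E\big[F_t\|P^{1/2}v_t\|_2^2\big]\ge-2\kappa\chi\,\E\big[\Ent_{\nu_t}f\big].
\]
Hence $\Ent_\nu f\le\mathrm e^{2\kappa\chi}\,\E[\Ent_{\nu_1}f]$.

The measure $\nu_1$ has coupling $K'$, and the definition of $\T_V(K')$ covers every external field. Therefore
\[
\E\big[\Ent_{\nu_1}f\big]\le\T_V(K')\sum_x\E\big[\nu_1(\Ent_xf)\big]\le\T_V(K')\sum_x\nu(\Ent_xf).
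\]
The last inequality uses $\E\nu_1=\nu$ and the concavity that follows from \eqref{eq-variational}. \qed

\section{The lower bound at criticality}\label{sec-lower}
We use the magnetization as a test function. Since $\Var_x(M_\Lambda)\le1$, the dynamics on a box $\Lambda$ with free boundary satisfies
\begin{equation}\label{eq-test}
\gap^{-1}\ge|\Lambda|^{-1}\av{M_\Lambda^2}.
\end{equation}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm-1}]
Let $K=\beta_cJ$. We have $\varphi_K(S)\ge1$ for every finite $S\ni0$. Indeed, if $\varphi_K(S)<1$, then the same inequality would hold for some $\beta>\beta_c$, and Claim~\ref{clm-SL} would give $\chi_\beta<\infty$ there.

Let $L\ge3$, and let $Q$ be a cube of side $\ell=\lfloor L/3\rfloor$. Sum the inequality $\varphi_K(Q-w)\ge1$ over $w\in Q$. Using \eqref{eq-surface} and $\beta_c\le A$, we get
\[
\ell^d\le\sum_{x\in Q,\ y\notin Q}K(y-x)\sum_{w\in Q}\av{\sigma_w\sigma_x}_{K,Q}\le C\ell^{d-\alpha}\chi_Q(K).
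\]
So some site $x_0\in Q$ satisfies $\sum_{w\in Q}\av{\sigma_{x_0}\sigma_w}_{K,Q}\ge c\ell^\alpha$.

For each $x\in\{\ell+1,\ldots,2\ell\}^d$, the translate of $Q$ that carries $x_0$ to $x$ is contained in $\Lambda_L$. Griffiths' inequalities then give $\av{M_{\Lambda_L}^2}_{K,\Lambda_L}\ge c\ell^{d+\alpha}$. By \eqref{eq-test} and Claim~\ref{clm-mix}, both $\gap^{-1}$ and $\tmix$ are at least $cL^\alpha$.
\end{proof}

\section{The two sides of the critical point}\label{sec-off}

\subsection{Proof of Theorem \ref{thm-2}(i)}
The bound $\Gamma(\beta)\le(2\chi_\beta)^c$ follows from Theorem~\ref{thm-tensor} and Claim~\ref{clm-mix}. Letting $L\to\infty$ in \eqref{eq-test} gives $\Gamma(\beta)\ge\chi_\beta$. It remains to show that $\chi_\beta$ diverges polynomially.

We use two classical facts, valid for $\beta_c/2\le\beta<\beta_c$; see \cite{AG}, and \cite{AF} for long-range couplings. The first is the mean-field bound $\chi_\beta\ge c/(\beta_c-\beta)$. The second is the Aizenman--Graham inequality, which we need only in the form
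\begin{equation}\label{eq-AG}
\frac{d\chi_\beta}{d\beta}\ge c\,\frac{\chi_\beta(\chi_\beta-C\mathcal B_\beta)}{\mathcal B_\beta},\qquad\text{where }\mathcal B_\beta=\sum_xG_{\beta J}(x)^2 .
\end{equation}

To bound $\mathcal B_\beta$, integrate \eqref{eq-derivative} between $J_i$ and $J_{i+1}$ in a finite volume. By \eqref{eq-remainder} and Proposition~\ref{prop-chi}, each two-point function increases by at most
\[
\beta\,2^{-i(d+\alpha)}\chi(J_{i+1})^2\le C\,2^{-i(d-\alpha)}.
\]
Summing over $i\ge k$ and passing to infinite volume gives
\[
G_{\beta J}(x)\le G_k(x)+C\,2^{-k(d-\alpha)}\qquad\text{for all }x.
\]
Multiply this by $G_{\beta J}(x)\le1$ and sum over $x$ to obtain
\[
\mathcal B_\beta\le C\,2^{k\alpha}+C\,2^{-k(d-\alpha)}\chi_\beta .
\]
Choosing $k$ with $2^{kd}\le\chi_\beta<2^{(k+1)d}$ yields $\mathcal B_\beta\le C\chi_\beta^{\alpha/d}$.

Once $\chi_\beta$ exceeds a large constant, \eqref{eq-AG} therefore shows that $\chi_\beta^{-(1-\alpha/d)}$ decreases at rate at least $c$. This quantity stays non-negative up to $\beta_c$, so
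\[
\chi_\beta\le C(\beta_c-\beta)^{-d/(d-\alpha)}.
\]
Together with the mean-field lower bound, this completes the proof. \qed

\subsection{Proof of Theorem \ref{thm-2}(ii)}
In this subsection, constants may also depend on $\beta$ and $J$.

\subsubsection*{Upper bound}
Let $T_n$ be the supremum of $\T_V(\beta J)$ over all subsets $V$ of a cube of side $2^n$. Split the cube into $2^d$ cubes of side $2^{n-1}$, and delete the couplings between them. By \eqref{eq-surface}, \eqref{eq-perturb} and subadditivity,
\[
T_n\le\exp\big(C2^{n(d-\alpha)}\big)\,T_{n-1}.
\]
Since $T_0=1$, we get $\log T_n\le C2^{n(d-\alpha)}$. Claim~\ref{clm-mix} now gives both upper bounds.

\subsubsection*{Lower bound}
Choose $\beta'\in(\beta_c,\beta)$ at which the pressure is differentiable. As in \cite{Leb2}, the free state and the plus state then have the same energy density $\sum_xJ(x)\av{\sigma_0\sigma_x}$. The plus state dominates term by term, and $J(x)>0$ for all $x\ne0$, so the two states have the same two-point function. By FKG,
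\[
G_{\beta'J}(x)\ge m^2\qquad\text{for all }x,
\]
where $m>0$ is the spontaneous magnetization at $\beta'$.

We first transfer this order to a finite box. Put $\epsilon=a(\beta-\beta')/4$. Fix $\ell$ so large that $S:=\frac12m^2\ell^{2d}$ satisfies $\epsilon S\ge U\ell^{d+\alpha}$. There is a constant $r$ such that $\av{M_B^2}_{\beta'J,W}\ge S$ whenever $B$ is a cube of side $\ell$ and $W$ contains its $r$-neighborhood.

For large $L$, choose a cube $Q$ of side $2^n\ell\in[L/4,L/2]$ whose $r$-neighborhood lies in $\Lambda_L$. Apply Lemma~\ref{lem-amplify} with $W=\Lambda_L$ and $K=\beta'J$. By \eqref{eq-added} and \eqref{eq-J}, we have $K^{(n)}\le\frac12(\beta+\beta')J$. Writing $M=M_{\Lambda_L}$ and using Griffiths' inequalities, we conclude that
\begin{equation}\label{eq-order}
\av{M^2}_{\frac12(\beta+\beta')J,\ \Lambda_L}\ge cL^{2d}.
\end{equation}

The remaining part of the coupling creates a bottleneck. Let $g=2\epsilon L^{-d-\alpha}$, and let $\nu$ be the zero-field measure on $\Lambda_L$ with coupling $\beta J(x-y)-g$ between distinct sites. This coupling is at least $\frac12(\beta+\beta')J$, so $\nu(M^2)\ge cL^{2d}$ by \eqref{eq-order}. The free Gibbs measure $\mu$ at $\beta$ is $\nu$ reweighted by $\mathrm e^{gM^2/2}$. By Jensen's inequality,
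\[
\mu(|M|\le1)\le\frac{\mathrm e^{g/2}}{\nu(\mathrm e^{gM^2/2})}\le\exp\Big(\frac g2-\frac g2\nu(M^2)\Big)\le C\exp(-cL^{d-\alpha}).
\]

Take $f=\operatorname{sign}(M)$, with $\operatorname{sign}(0)=0$. For large $L$ we have $\Var_\mu f=\mu(M\ne0)\ge\frac12$. A spin flip changes $f$ only if one of the two configurations has $|M|\le1$, and such a pair contributes at most four times the smaller of their probabilities to $\mathcal E(f)$. Hence $\mathcal E(f)\le4L^d\mu(|M|\le1)$. This gives $\gap^{-1}\ge\exp(cL^{d-\alpha})$ for large $L$, and the bound on $\tmix$ follows from Claim~\ref{clm-mix}. \qed

\section{The hierarchical model}\label{sec-hier}
Here the truncated model is a product of independent cubes. The Simon--Lieb step is then unnecessary, and so is the restriction $\alpha<1$.

\begin{proof}[Proof of Theorem \ref{thm-3}]
Let $\chi_k=2^{-dk}\av{M_B^2}_{H_k,B}$, where $B$ is a cube of side $2^k$ and $H_k$ is as in \eqref{eq-hier}. By symmetry, every row sum of the two-point function on $B$ equals $\chi_k$. For $k\le n$, we also regard $H_k$ as a coupling on $\Lambda_{2^n}$, under which the cubes of side $2^k$ are independent.

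\emph{Upper bound.} Suppose that $\beta\chi_k\ge U2^{k\alpha}$ for some $k$. Apply Lemma~\ref{lem-amplify} with $\ell=2^k$, $\epsilon=\beta$ and $K=H_k$. Then $K^{(i)}=H_{k+i}$, and the lemma shows that $2^{-dn}\chi_n$ is bounded away from zero as $n\to\infty$. This cannot happen for $\beta<\beta_c$. By continuity in $\beta$,
\[
\beta\chi_k\le U2^{k\alpha}\qquad\text{for all }k\ge0\text{ and }\beta\le\beta_c.
\]
In particular, $\beta_c\le U$. The row sums of $H_k-H_{k-1}$ are at most $\beta2^{-k\alpha}$. By Lemma~\ref{lem-step}, each level therefore costs a factor of at most $\mathrm e^{2U}$. Thus $\T_{\Lambda_L}(H_n)\le\mathrm e^{2Un}=L^{2U/\log2}$, and Claim~\ref{clm-mix} applies.

\emph{Lower bound.} Interpolate linearly between $H_{k-1}$ and $H_k$ on a cube of side $2^k$. Summing \eqref{eq-derivative} over $y$ shows that the row sum $\chi(t)$ satisfies $\chi'(t)\le\beta2^{-k\alpha}\chi(t)^2$. Hence
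\[
\chi_k^{-1}\ge\chi_{k-1}^{-1}-\beta2^{-k\alpha}.
\]
If $\chi_n^{-1}>\beta\sum_{k>n}2^{-k\alpha}$ for some $n$, then the sequence $(\chi_k)$ is bounded. This condition is open in $\beta$, so it fails at $\beta_c$. Consequently $\beta_c\chi_n\ge(2^\alpha-1)2^{n\alpha}$. The lower bounds now follow from $\beta_c\le U$, \eqref{eq-test} and Claim~\ref{clm-mix}.
\end{proof}

\section{Concluding remarks and open problems}\label{sec-open}
\begin{itemize}
\item The exponent in our upper bound is far from the lower bound $\alpha$, and we made no attempt to optimize it. The proof does not show that a dynamical exponent exists.

\begin{question}
For the critical Dyson model with free boundary, does $\log(\gap^{-1})/\log L$ converge? Is the limit strictly larger than $\alpha$ when $\frac12<\alpha<1$?
\end{question}

\item In the critical upper bound, the assumption $\alpha<1$ is used only to pass from Lemma~\ref{lem-local} to Proposition~\ref{prop-chi}. Polynomial mixing follows for any $\alpha$ at which the conclusion of that proposition holds. We expect it to hold as long as the critical behavior is governed by the tail of $J$, and to fail in the short-range universality class. In particular, our results say nothing about the nearest-neighbor model on $\Z^3$ or $\Z^4$.

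\begin{question}
Let $d\in\{2,3\}$. Does $\chi(J_k)=O(2^{k\alpha})$ hold at $\beta_c$ for some $\alpha>d/2$?
\end{question}

\item Theorem~\ref{thm-2}(ii) concerns a fixed $\beta>\beta_c$. On trees, the crossover between polynomial and exponential behavior was determined in \cite{DLP}. The natural analogue here involves the spontaneous magnetization $m(\beta)$.

\begin{question}
Under the free boundary condition, is $\log(\gap^{-1})$ of order $\log L+m(\beta)^2L^{d-\alpha}$ for the Dyson model with $\frac12<\alpha<1$, uniformly in $\beta_c\le\beta\le2\beta_c$?
\end{question}
\end{itemize}

\end{document}
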